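\documentclass[12pt]{amsart}
\usepackage{amsmath,amsfonts,amsthm,amssymb}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem*{remark}{Remark}
\numberwithin{equation}{section}
\newcommand{\Vol}{\operatorname{Vol}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cB}{\mathcal{B}}
\begin{document}
\title{Volume growth, integral Ricci curvature, and ALE ends}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{abstract}
We sharpen the volume growth theorems of Tian and Viaclovsky. First, on a noncollapsed manifold of dimension $n\geq 3$, we bound the volume ratio of a ball by a linear function of $\int Ric_-^{n/2}$, assuming nothing about the Sobolev constant, the topology, or the decay of the curvature. The exponent and the linear dependence are optimal. Second, we show that a complete noncollapsed manifold with $|Rm|=o(r^{-2})$ has finitely many ends, all ALE of order $0$. As a consequence, orbifold compactness for critical metrics in dimension four requires neither a Sobolev constant bound nor a Betti number bound.
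\end{abstract}
\maketitle

\section{Introduction}

Let $(M,g)$ be a complete, connected Riemannian manifold of dimension $n\geq3$, and let $Ric_-\geq 0$ be the negative part of the lowest eigenvalue of the Ricci tensor. Estimates of the form
\begin{align}\label{evg}
\Vol(B(p,r))\leq Cr^n
\end{align}
are known under several weakenings of the condition $Ric\geq0$; see \cite{Ca} for a survey. A bound on $Ric_-$ in $L^q$ with $q>n/2$ gives (\ref{evg}) on bounded scales \cite{Ga}, \cite{PW}. The scale invariant exponent $q=n/2$ behaves differently. Carron showed that if $Ric_-\in L^{n/2}\cap L^q$ for some $q>n/2$, then (\ref{evg}) holds up to a factor $(\log r)^{n/2-1}$, and he gave examples in which this factor appears \cite[Theorems A and D]{Ca}. He obtains (\ref{evg}) itself, with a constant depending on $g$, from a Sobolev inequality together with integrability of $Ric_-$ for exponents on both sides of $n/2$ \cite[Section 2]{Ca}. For conformal metrics on $\mathbb{R}^n$, see \cite{ACT}.

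The estimate (\ref{evg}) is also the central point in the compactness theory of critical metrics. For this purpose, Tian and Viaclovsky studied noncompact spaces satisfying
\begin{align}
\label{nc}
\Vol(B(x,s))&\geq vs^n \quad\mbox{for all } x\in M,\ s>0,\\
\label{decay}
|Rm|&=o(r^{-2}) \quad\mbox{as } r=d(p,\cdot)\rightarrow\infty.
\end{align}
They proved (\ref{evg}), and that there are finitely many ends, each ALE of order $0$, under either of two additional hypotheses. In \cite{TV1} the first Betti number is assumed finite. In \cite[Theorem 1.1]{TV3}, $M$ is assumed to satisfy the Euclidean Sobolev inequality, which implies (\ref{nc}), and $Ric_-$ is assumed to lie in $L^{n/2}$.

We show that the Sobolev inequality is not needed, and that either one of the two curvature hypotheses of \cite[Theorem 1.1]{TV3} suffices for (\ref{evg}). Our main result is local and quantitative. We write $\omega_n$ for the volume of the Euclidean unit ball.

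\begin{theorem}\label{main}
Given $n\geq3$ and $v,\eta>0$, there is a constant $C=C(n,v,\eta)$ with the following property. Let $(M^n,g)$ be complete, let $p\in M$ and $r>0$, and assume that
\begin{align*}
\Vol(B(x,s))\geq vs^n \quad\mbox{whenever } d(p,x)+s\leq 2r.
\end{align*}
Then
\begin{align}\label{mainest}
\Vol(B(p,r))\leq\Big((1+\eta)\,\omega_n+C\int_{B(p,2r)}Ric_-^{n/2}\,dV\Big)r^n.
\end{align}
\end{theorem}

By Carron's examples, the lower volume bound cannot be omitted. We will see in Section \ref{last} that the exponent $n/2$ cannot be lowered, that the linear dependence on the integral cannot be improved, and that the hypotheses do not control the Sobolev constant.

\begin{corollary}\label{global}
If $(M^n,g)$ is complete and satisfies (\ref{nc}), and $\Lambda=\int_M Ric_-^{n/2}dV$ is finite, then $\Vol(B(x,r))\leq C(1+\Lambda)r^n$ for all $x$ and $r$, and $M$ has at most $C(1+\Lambda)$ ends, where $C=C(n,v)$.
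\end{corollary}

Our second theorem keeps the curvature decay and discards the other hypotheses. We call an end {\em ALE of order $0$} if it is diffeomorphic to the complement of a ball in $\mathbb{R}^n/\Gamma$, where $\Gamma\subset O(n)$ is finite and acts freely on $S^{n-1}$, in such a way that $g_{ij}=\delta_{ij}+o(1)$ and $\partial g_{ij}=o(r^{-1})$.

\begin{theorem}\label{ale}
Given $n\geq3$ and $v>0$, there is $\kappa_0>0$ with the following property. Let $(M^n,g)$ be complete and noncompact, let $r=d(p,\cdot)$, and assume that outside a compact set
\begin{align*}
\Vol(B(x,r(x)/2))\geq v\,r(x)^n,\qquad |Rm|\leq\kappa_0r^{-2}.
\end{align*}
Then (\ref{evg}) holds with a constant depending on $g$, and $M$ has finitely many ends, each diffeomorphic to $(0,\infty)\times S^{n-1}/\Gamma$ for some $\Gamma$. If (\ref{decay}) holds, then each end is ALE of order $0$.
\end{theorem}

Lott obtained the topological conclusion assuming in addition either a pinched volume ratio or a large-scale convexity condition \cite[Theorems 1 and 3]{Lo}. It is false for $n=2$ \cite[Theorem 2]{Lo}. The result of \cite{TV1} is quoted in \cite{Ca} without the Betti number hypothesis, but the proof in \cite{TV1} uses that hypothesis.

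Finally, consider the classes of metrics on four-manifolds treated in \cite{TV2} and \cite{TV3}: self-dual or anti-self-dual metrics of constant scalar curvature, metrics with harmonic curvature, and K\"ahler metrics of constant scalar curvature.

\begin{corollary}\label{compact}
Let $(M_i,g_i)$ be closed, connected, unit volume four-manifolds in one of these classes, with
\begin{align*}
\int_{M_i}|Rm|^2dV\leq\Lambda,\qquad \Vol(B(x,s))\geq vs^4 \ \mbox{ for } s\leq \operatorname{diam}(M_i)/2.
\end{align*}
Then $\Vol(B(x,s))\leq C(v)(1+\Lambda)s^4$ for all $x$ and $s$. A subsequence converges, smoothly away from finitely many points, to a compact, connected, critical Riemannian multi-fold in the sense of \cite{TV2}.
\end{corollary}

An upper volume bound under these hypotheses was asserted by Anderson \cite{An}. Tian and Viaclovsky pointed out that his argument is incomplete \cite[Section 4]{TV3}. Their own proof requires a bound on either the first Betti number or the Sobolev constant.

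\subsection{Method and sources}
To prove Theorem \ref{main}, we solve a Schr\"odinger equation with potential $Ric_-$ and use the solution to change the metric conformally. The new metric has Bakry--\'Emery curvature bounded below along all geodesics of interest, provided they avoid a number of small balls that is linear in the curvature integral. We then sort points according to where their shortest paths to these balls arrive, and bound the volume of each class by comparison geometry.

The conformal change is the time change studied by Han and Sturm \cite{HS}, and used for Kato bounds on the Ricci curvature by Carron, Mondello and Tewodrose \cite{CMT}. The sorting of geodesics goes back to Cai \cite{Cai} and Liu \cite{Liu}, who assumed $Ric\geq0$ outside a compact set. The induction on scales in Section \ref{local} is in the spirit of \cite[Proposition 3.1]{TV3}, and the chaining of balls is as in \cite{HK}. The proof of Theorem \ref{ale} is independent. As in \cite{Lo} and \cite{TV1}, it uses the rigidity of flat volume cones.

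\section{Conformal changes and local regularity}\label{local}

In this section and the next we assume the hypotheses of Theorem \ref{main}, rescaled so that $r=1$. Put
\begin{align*}
U=B(p,2),\qquad \rho_0=2-d(p,\cdot),\qquad 2^*=\frac{2n}{n-2}.
\end{align*}
Fix a smooth function $P>Ric_-$ on $M$, and let $\cE(A)=\int_AP^{n/2}dV$. By approximation, it is enough to prove (\ref{mainest}) with $P$ in place of $Ric_-$. Unless otherwise stated, $C$ and $c$ denote positive constants depending only on $n$ and $v$.

Given a smooth function $u>0$ and a number $0<\gamma\leq n^{-2}$, set $f=\gamma\log u$, $\phi=(n-2)f$, and
\begin{align*}
\tilde g=u^{2\gamma}g,\qquad d\tilde V=u^{2\gamma}dV=e^{-\phi}dV_{\tilde g}.
\end{align*}
Lengths, distances and balls for $\tilde g$ are written $\tilde L$, $\tilde d$ and $\tilde B$. Note that $|\tilde\nabla\psi|_{\tilde g}^2\,d\tilde V=|\nabla\psi|^2dV$. The formulas for a conformal change show that the Bakry--\'Emery tensor of dimension $n+1$ is
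\begin{align}\label{BE}
\begin{split}
\cR&:=Ric_{\tilde g}+\tilde\nabla^2\phi-d\phi\otimes d\phi\\
&=Ric-(\Delta f)g-(n-1)(n-2)\,df\otimes df.
\end{split}
\end{align}

\begin{lemma}\label{comp}
If $-\Delta u\geq(P/\gamma-W)u$, then $\cR\geq-\gamma Wg$.

Let $J(t)$ be the density of $\tilde V$ in polar coordinates along a minimizing $\tilde g$-geodesic of length $T$ starting at $y$. If $\cR\geq-\kappa\tilde g$ along this geodesic, where $\kappa\geq 0$, then
\begin{align}\label{jac1}
J(t)\leq C(n,\kappa T^2)\,(t/s)^nJ(s),\qquad 0<s\leq t\leq T.
\end{align}
If also $\phi\geq0$ along the geodesic, then
\begin{align}\label{jac2}
J(t)\leq t^{n-1}e^{\phi(y)+\kappa t^2}.
\end{align}
\end{lemma}
\begin{proof}
The first assertion follows from (\ref{BE}), because $-\Delta f\geq P-\gamma W+\gamma^{-1}|\nabla f|^2$. Inequality (\ref{jac1}) is the usual comparison theorem for $\cR$; see \cite{WW}. For (\ref{jac2}) we follow \cite{WW} and \cite{Ya}. The mean curvature $H=(\log J+\phi)'$ satisfies $(t^2H)'\leq n-1+t^2\phi''+\kappa t^2$. Integrating twice gives
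\begin{align*}
\log\frac{J(t)}{t^{n-1}}\leq\phi(y)-\frac2t\int_0^t\phi+\frac{\kappa t^2}{6},
\end{align*}
which implies (\ref{jac2}).
\end{proof}

\begin{definition}
A {\em scale function} is a $1$-Lipschitz function $\rho$ on $U$ with $0<\rho\leq\rho_0$. It is {\em $\epsilon$-small} if $\cE(B(x,\rho(x)/10))\leq\epsilon$ for all $x$. It is {\em regular} if, for all $x$, all $s\leq\rho(x)/10$ and all smooth $\psi$,
\begin{align}\label{reg}
\begin{split}
\Vol(B(x,s))&\leq2\omega_ns^n,\\
\inf_{a\in\mathbb{R}}\int_{B(x,s)}|\psi-a|^2dV&\leq C_Ps^2\int_{B(x,3s)}|\nabla\psi|^2dV.
\end{split}
\end{align}
Here $C_P$ is a large constant depending only on $n$, fixed in the proof of Proposition \ref{epsreg}.
\end{definition}

Let $d_\rho$ be the length distance of $\rho^{-2}g$ on $U$, and let $N_D(x)$ be the open $d_\rho$-ball of radius $D$. The functions $\log\rho$ and $\log\rho_0$ are $1$-Lipschitz for $d_\rho$. Hence $N_D(x)$ is relatively compact in $U$. It contains $B(x,(1-e^{-D})\rho(x))$.

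Put $\theta=10^{-4}$ and $B_x=B(x,\theta\rho(x))$. Choose a maximal family of points $x_i$ for which the balls $\frac14B_{x_i}$ are disjoint, and write $B_i=B_{x_i}$ and $\rho_i=\rho(x_i)$. These {\em Whitney balls} $B_i$ cover $U$.

Suppose that $\rho$ is regular. Then each $20B_i$ meets at most $C$ of the balls $20B_j$, so $N_D(x)$ meets at most $C(D)$ Whitney balls. We will use the following standard consequences of (\ref{reg}) and the lower volume bound. First, for $B=B(x,s)$ with $s\leq20\theta\rho(x)$, and $\psi_B$ the mean of $\psi$ on $B$,
\begin{align}\label{sob}
\Vert\psi-\psi_B\Vert_{L^{2^*}(B)}\leq C\Vert\nabla\psi\Vert_{L^2(15B)};
\end{align}
see \cite[Theorem 5.1]{HK}. Second, Moser iteration gives the mean value inequality for nonnegative subharmonic functions, and the weak Harnack inequality: if $u>0$ and $\Delta u\leq\Theta\rho^{-2}u$ on $1000B_x$, then, with $t_0=\frac{n-1}{n-2}$,
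\begin{align}\label{harn}
\Big(\rho(x)^{-n}\int_{10B_x}u^{t_0}dV\Big)^{1/t_0}\leq C(\Theta)\inf_{10B_x}u.
\end{align}
Third, if we rescale so that $B_x$ has radius one, the Dirichlet Green's function of $1-\Delta$ on $4B_x$ is at most $Cd(\cdot,\cdot)^{2-n}$. This follows by integrating the Gaussian heat kernel bound implied by (\ref{sob}). For these facts, see \cite[Chapters 2, 4 and 5]{SC}.

At the exponent $n/2$ there is no pointwise upper bound for solutions of our equation. The next lemma shows that their integrals along geodesics are nevertheless controlled.

\begin{lemma}\label{trace}
There is $\epsilon_1=\epsilon_1(n,v)>0$ with the following property. Given $D\geq2$ and $\Theta,\delta>0$, let $\gamma$ be sufficiently small in terms of $n,v,D,\Theta,\delta$. Let $\rho$ be regular and $\epsilon$-small, with $\epsilon^{2/n}\leq\epsilon_1\gamma$. Suppose that $u>0$ satisfies
\begin{align}\label{eqn}
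\Big|\frac{\Delta u}{u}+\frac P\gamma\Big|\leq\Theta\rho^{-2}
\end{align}
on $N_{D+1}(x)$, and let $\lambda=\inf_{N_D(x)}u^\gamma$. Then:
\begin{itemize}
\item[(a)] $\tilde L(\sigma)\leq\lambda\,(L(\sigma)+\delta\rho(x))$ for every minimizing $g$-geodesic $\sigma$ contained in $N_D(x)$;
\item[(b)] $\int_{N_D(x)}(\lambda^{-n}u^{n\gamma}-1)\,dV\leq\delta\rho(x)^n$;
\item[(c)] $\inf_{B_y}u^\gamma\leq(1+\delta)\lambda$ for every $y\in N_{D-1}(x)$.
\end{itemize}
\end{lemma}
\begin{proof}
In this proof $C$ may also depend on $D$ and $\Theta$. Let $B$ be a Whitney ball meeting $N_D(x)$, and let $m_B=\inf_Bu$. Rescale so that $B$ has radius one. Then $|\Delta u+Pu/\gamma|\leq\Theta'u$ on $1000B$, with $\Theta'=\Theta'(\Theta)$, and the $L^{n/2}$ norm of $P/\gamma$ on $20B$ is at most $\epsilon_1$.

By (\ref{harn}), $\Vert u\Vert_{L^{t_0}(10B)}\leq Cm_B$. For $t_0\leq t\leq n^2$ and a cutoff function $\zeta$ supported in $10B$, multiplying by $\zeta^2u^{t-1}$ and using (\ref{sob}) gives
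\begin{align*}
\Vert\zeta u^{t/2}\Vert_{2^*}^2\leq C(n,v)\,\epsilon_1\Vert\zeta u^{t/2}\Vert_{2^*}^2+C\int(\zeta^2+|\nabla\zeta|^2)u^t\,dV.
\end{align*}
We choose $\epsilon_1$ so that the first term on the right can be absorbed. Finitely many steps then give $\Vert u\Vert_{L^{n^2}(4B)}\leq Cm_B$. Consequently $h=(P/\gamma+\Theta'+1)u$ satisfies
\begin{align*}
\Vert h\Vert_{L^t(4B)}\leq Cm_B,\qquad\frac1t=\frac2n+\frac1{n^2}.
\end{align*}

Let $w\in H^1_0(4B)$ solve $(1-\Delta)w=h$. Then $w\geq0$, and $(u-w)_+$ is subharmonic and at most $u$. The mean value inequality gives $u\leq w+Cm_B$ on $B$. Let $T_s$ be the set of points of $4B$ within distance $s$ of $\sigma\cap B$. Since $\sigma$ is minimizing, $\Vol(T_s)\leq Cs^{n-1}$, and $\sigma$ has length at most $2s$ in any ball of radius $s$. Summing over dyadic $s\leq16$, the Green's function bound and H\"older's inequality give
\begin{align*}
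\int_{\sigma\cap B}w\leq C\sum_ss^{3-n}\int_{T_s}h\,dV\leq Cm_B\sum_ss^{2-(n-1)/t}\leq Cm_B,
\end{align*}
because $2-(n-1)/t=1/n+1/n^2>0$. Thus $\int_{\sigma\cap B}u\leq Cm_B$.

By (\ref{harn}), the numbers $m_B$ are comparable for intersecting Whitney balls. Hence they are all at most $Cm$, where $m=\inf_{N_D(x)}u$. Returning to the original scale and summing, we find
\begin{align*}
\int_\sigma u\leq Cm\rho(x),\qquad\int_{N_D(x)}u\,dV\leq Cm\rho(x)^n.
\end{align*}
The second inequality also gives $\inf_{B_y}u\leq Cm$. Since $z^a\leq1+az$ for $z\geq1$ and $0\leq a\leq1$, assertions (a), (b) and (c) hold with $C\gamma$ in place of $\delta$.
\end{proof}

\begin{lemma}\label{model}
After decreasing $\epsilon_1$, the following holds. Given $D\geq2$ and $\delta>0$, let $\gamma$ be sufficiently small, and let $\rho$ be as in Lemma \ref{trace}. Then for each $x$ there is a function $u$ satisfying (a), (b) and (c) with $\lambda=1$, such that $\cR\geq-\delta\rho(x)^{-2}\tilde g$ on $N_D(x)$.
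\end{lemma}
\begin{proof}
Let $u$ be the first Dirichlet eigenfunction of $-\Delta-P/\gamma$ on $N_{D+1}(x)$, normalized so that $\lambda=1$. Testing with a cutoff function in $B_x$ shows that the eigenvalue is at most $C\rho(x)^{-2}$. Applying H\"older's inequality and (\ref{sob}) on each Whitney ball gives
\begin{align*}
\gamma^{-1}\int P\psi^2dV\leq C\epsilon_1\int(|\nabla\psi|^2+\rho^{-2}\psi^2)\,dV.
\end{align*}
If $C\epsilon_1\leq1$, the eigenvalue is therefore at least $-C(D)\rho(x)^{-2}$. So (\ref{eqn}) holds with $\Theta=\Theta(n,v,D)$, and Lemmas \ref{comp} and \ref{trace} apply.
\end{proof}

\begin{proposition}\label{epsreg}
There is $\epsilon_0=\epsilon_0(n,v)>0$ such that every $\epsilon_0$-small scale function is regular. If $\rho$ is $\epsilon$-small with $\epsilon\leq\epsilon(n,v,\eta)$, then moreover
\begin{align}\label{sharp}
\Vol(B(x,s))\leq(1+\eta)\omega_ns^n\quad\mbox{for }\rho(x)/10\leq s\leq\rho(x)/2.
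\end{align}
\end{proposition}
\begin{proof}
Suppose first that $\rho$ is regular and $\epsilon$-small. Rescale so that $\rho(x)=1$, and take $u$ from Lemma \ref{model} with $D=2$. On $N_2(x)\supset B(x,4/5)$ we have $\tilde g\geq g$, $d\tilde V\geq dV$ and $\phi\geq0$. By (b), the integral of $\phi$ over this set is at most $\delta$.

Put $\xi=\delta^{1/(n+1)}$. Since $\Vol(B(x,\xi))\geq v\xi^n$, there is $y\in B(x,\xi)$ with $\phi(y)\leq\xi/v$. For $1/10\leq s\leq1/2$, assertion (a) gives $B(x,s)\subset\tilde B(y,s+2\xi)$, and the latter ball is relatively compact in $N_2(x)$. By (\ref{jac2}),
\begin{align*}
\Vol(B(x,s))\leq\omega_n(s+2\xi)^ne^{\xi/v+\delta}.
\end{align*}
This is (\ref{sharp}) when $\delta$ is small.

Next let $1/10\leq s\leq1/5$, and put $\tilde B=\tilde B(x,s+\delta)\supset B(x,s)$. Minimizing $\tilde g$-geodesics between points of $\tilde B$ lie in $B(x,3s)$. The segment inequality \cite[Theorem 2.11]{CC}, whose proof uses only (\ref{jac1}), gives
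\begin{align*}
\inf_a\int_{\tilde B}|\psi-a|^2d\tilde V\leq C(n)s^2\int_{B(x,3s)}|\nabla\psi|^2dV.
\end{align*}
We take $C_P$ larger than this $C(n)$ and than the corresponding Euclidean constant. Then (\ref{reg}) holds for all $s\leq\rho(x)/5$, provided $\epsilon\leq\epsilon_0(n,v)$.

Now let $\rho$ be any $\epsilon_0$-small scale function. Each $2^{-k}\rho$ is $\epsilon_0$-small. It is regular for large $k$, since $g$ is smooth and $\overline U$ is compact. We have just shown that regularity of $2^{-k}\rho$ implies that of $2^{1-k}\rho$ for $k\geq1$. So $\rho$ is regular.
\end{proof}

\section{Proof of Theorem \ref{main}}

Let $\Lambda=\cE(U)$. We will choose small constants $\tau,\delta,\gamma,\epsilon$ in this order, all depending only on $n$ and $v$, with $\epsilon\leq\epsilon_0$. We take
\begin{align*}
\tau\leq10^{-2},\qquad D=\log(1/\tau)+5,\qquad\delta=\min\{\theta,\tau/12\}.
\end{align*}
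The constants $C$ and $c$ never depend on $\gamma$ or $\epsilon$. They may depend on $\tau$ after it has been fixed in Lemma \ref{shell}.

For $x\in U$, let $e(x)$ be the largest $s\leq\rho_0(x)$ with $\cE(B(x,s))\leq\epsilon$. If $e(x)<\rho_0(x)$, then $\cE(B(x,e(x)))=\epsilon$. The radii of these balls are bounded away from zero. Select a maximal disjoint family among them, in order of increasing dyadic size. There are at most $\Lambda/\epsilon$ selected balls. Whenever $e(x)<\rho_0(x)$, the ball $B(x,e(x))$ meets a selected ball $B(z,e(z))$ with $e(z)\leq2e(x)$.

Let $Z$ consist of $p$ and the selected centers. Put $r_p=\min\{e(p),1/100\}$, and $r_z=e(z)$ for the other points of $Z$. Define
\begin{align}\label{rho}
\rho(x)=\min\Big\{\rho_0(x),\ \min_{z\in Z}\big(r_z+d(x,z)\big)\Big\}.
\end{align}
Then $\rho\leq5e$, so $\rho$ is an $\epsilon$-small scale function. It is regular by Proposition \ref{epsreg}.

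\begin{proposition}\label{count}
For $R\leq1/100$, let $K$ be the number of Whitney balls meeting
\begin{align*}
X_R=\{x\in B(p,1):R/2<\rho(x)\leq R\}.
\end{align*}
Then $K\leq C(1+\Lambda/\epsilon)$.
\end{proposition}

We first explain why this proves the theorem. Summing over dyadic values of $R$, the part of $B(p,1)$ where $\rho\leq1/100$ has volume at most $C(1+\Lambda/\epsilon)$. From any other point of $B(p,1)$, follow a minimizing geodesic toward $p$. Since $\rho(p)\leq1/100$, it reaches $X_{1/100}$ within $d_\rho$-distance $100$. Therefore
\begin{align}\label{linear}
\Vol(B(p,1))\leq C(1+\Lambda/\epsilon).
\end{align}
If $\Lambda\leq\epsilon(n,v,\eta)$, we obtain (\ref{mainest}) by applying (\ref{sharp}) to the scale function $\rho_0$ at $p$. Otherwise (\ref{mainest}) follows from (\ref{linear}).

The rest of this section proves Proposition \ref{count}. Fix $R$, and let $\cT$ be the set of indices of the $K$ balls in question. We may assume $K>0$.

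\subsection{A forest of Whitney balls}
For each index $i$, put
\begin{align*}
S_i=\bigcup_{y\in B_i}\overline{B}\big(y,(1-\tau)\rho(y)\big)\subset N_{D-2}(x_i).
\end{align*}
Say that $j$ is a {\em child} of $i$ if $B_j$ meets $S_i$ and $\rho_j\leq20\tau\rho_i$.

\begin{lemma}\label{shell}
For a suitable choice of $\tau$, and $\epsilon$ sufficiently small, the children of any index $i$ satisfy $\sum_j\rho_j^n\leq\frac12\rho_i^n$.
\end{lemma}
\begin{proof}
Rescale so that $\rho_i=1$, and take the metric $\tilde g$ on $N_D(x_i)$ given by Lemma \ref{model}. Let $\{y_a\}$ be a finite $\delta$-dense subset of $B_i$, and put
\begin{align*}
b(q)=\max_a\big(\rho(y_a)-\tilde d(y_a,q)\big).
\end{align*}
Since $\tilde d\geq d$, we have $b\leq\rho$. Let $j$ be a child of $i$ and $q\in\frac14B_j$. There is $y\in B_i$ with
\begin{align*}
\rho(y)-d(y,q)\geq\tau\rho(y)-2\theta\rho_j\geq3\tau/4.
\end{align*}
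Moving $y$ to a nearby $y_a$ and using (a), we get $b(q)\geq3\tau/4-3\delta\geq\tau/2$. Thus the disjoint balls $\frac14B_j$ all lie in
\begin{align*}
\Sigma=\{\tau/2\leq b\leq21\tau\}.
\end{align*}

Divide $\{b\geq\tau/2\}$ into cells, assigning each point to the least $a$ which attains the maximum. The cell of $y_a$ lies in $\overline B(y_a,\rho(y_a)-\tau/2)$, a compact subset of $N_D(x_i)$. By the triangle inequality, it contains the minimizing $\tilde g$-geodesics from $y_a$ to its points. Along such a geodesic $b=\rho(y_a)-t$, so $\Sigma$ occupies an interval of length at most $21\tau$ in $[1/2,2]$. Compare with the interval $[1/4,1/2]$ using (\ref{jac1}), and sum over the cells. By (b), we obtain
\begin{align*}
\Vol(\Sigma)\leq\tilde V(\Sigma)\leq C\tau\,\tilde V(N_1(x_i))\leq C\tau.
\end{align*}
Hence $\sum_j\rho_j^n\leq C\tau$, with $C$ independent of $\tau$. We fix $\tau$ so that $C\tau\leq1/2$.
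\end{proof}

Let $\cF$ be the smallest set of indices which contains $\cT$ and contains the children of each of its elements. Since radii decrease by a factor of at least $5$ in each generation, the corresponding balls lie in $B(p,11/10)$. In particular $\cF$ is finite. On these balls $\rho\leq3R<\rho_0$, so the minimum in (\ref{rho}) is attained by a point of $Z$. Put
\begin{align*}
G=\bigcup_{i\in\cF}N_D(x_i),
\end{align*}
a relatively compact subset of $U$.

We now make the set of all indices into a forest. For $j\in\cF\setminus\cT$, choose a parent $\pi(j)\in\cF$ of which $j$ is a child. If $j\notin\cF$ and $2B_j$ meets $G$, attach $j$ as a leaf to some $\pi(j)\in\cF$ for which $2B_j$ meets $N_D(x_{\pi(j)})$. All remaining indices are isolated vertices. We have $d_\rho(x_j,x_{\pi(j)})\leq D+1$, so the vertices have degree at most $C$. By Lemma \ref{shell},
\begin{align}\label{pack}
\sum_{j:\,\pi^l(j)=i}\rho_j^n\leq C2^{-l}\rho_i^n\quad\mbox{for all } i \mbox{ and all } l\geq0.
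\end{align}

Next we cut the forest into trees carrying little curvature. Work from the leaves toward the roots. Mark a vertex, and cut the edge to its parent, when the sum of $\cE(B_j)$ over this vertex and its remaining descendants exceeds $\epsilon$. Since $\cE(B_j)\leq\epsilon$ and the degrees are bounded, each resulting tree $T$ satisfies $\sum_{j\in T}\cE(B_j)\leq C\epsilon$. The set $\cM$ of marked vertices satisfies
\begin{align}\label{marks}
\#\cM\leq C\Lambda/\epsilon.
\end{align}
The root of each tree is marked, belongs to $\cT$, or is an isolated vertex.

Choose $\chi_i\in C_c^\infty(2B_i)$ with $0\leq\chi_i\leq1$ and $\chi_i=1$ on $B_i$, and put
\begin{align*}
W=\sum_{i\ \mathrm{a\ root}}\rho_i^{-2}\chi_i,\qquad F=\sum_{i\in\cT}\rho_i^{-2}\chi_i.
\end{align*}
Then $F\leq W\leq C\rho^{-2}$, and
\begin{align}\label{WF}
W=F\quad\mbox{on }\ G\setminus\bigcup_{j\in\cM}2B_j.
\end{align}

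\begin{lemma}\label{form}
For all $\psi\in C_c^\infty(U)$,
\begin{align*}
\int P\psi^2dV\leq C\epsilon^{2/n}\int(|\nabla\psi|^2+W\psi^2)\,dV.
\end{align*}
\end{lemma}
\begin{proof}
Let $a_j$ be the mean of $\psi$ on $B_j$, and let $I_j=\int_{N_{D+2}(x_j)}|\nabla\psi|^2dV$. By bounded overlap, $\sum_jI_j\leq C\int|\nabla\psi|^2dV$.

Fix a tree $T$ with root $o$. Put $b_o=a_o$, and $b_j=a_j-a_{\pi(j)}$ for the other $j\in T$. Applying (\ref{sob}) along a chain of at most $C$ Whitney balls gives $\rho_j^{n-2}b_j^2\leq CI_j$ for $j\neq o$. Also $\rho_o^{n-2}b_o^2\leq C\rho_o^{-2}\int_{B_o}\psi^2dV$. Now $a_j=\sum_lb_{\pi^l(j)}$, where the sum stops at $o$. By Minkowski's inequality and (\ref{pack}),
\begin{align*}
\Big(\sum_{j\in T}\rho_j^n|a_j|^{2^*}\Big)^{1/2^*}
&\leq\sum_{l\geq0}\Big(C2^{-l}\sum_{i\in T}\rho_i^n|b_i|^{2^*}\Big)^{1/2^*}\\
&\leq C\Big(\sum_{i\in T}\rho_i^{n-2}b_i^2\Big)^{1/2}.
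\end{align*}
Let $U_T=\bigcup_{j\in T}B_j$. Using (\ref{sob}) on each $B_j$, we conclude that
\begin{align*}
\Vert\psi\Vert^2_{L^{2^*}(U_T)}\leq C\sum_{j\in T}I_j+C\rho_o^{-2}\int_{B_o}\psi^2dV.
\end{align*}
Since $\cE(U_T)\leq C\epsilon$, the lemma follows from H\"older's inequality and summation over $T$.
\end{proof}

\subsection{The conformal metric}
Let $\mathcal H$ be the completion of $C_c^\infty(U)$ for the norm $\Vert\psi\Vert_{\mathcal H}^2=\int(|\nabla\psi|^2+W\psi^2)dV$. Since $U$ is connected and $W\not\equiv0$, we have $\mathcal H\subset H^1_{loc}(U)$. We require that $C\epsilon^{2/n}\leq\gamma/2$ in Lemma \ref{form}. Then minimization in $\mathcal H$ gives a solution $u\geq 0$ of
\begin{align}\label{ueq}
-\Delta u+Wu-Pu/\gamma=F.
\end{align}
It is smooth, and it is positive by the strong maximum principle.

The source $F$ serves to normalize $u$ on the balls we wish to count. Testing (\ref{ueq}) with $u$ gives
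\begin{align*}
\tfrac12\int Fu^2dV\leq\tfrac12\Vert u\Vert_{\mathcal H}^2\leq\int Fu\,dV,
\end{align*}
so $\int Fu^2dV\leq4\int F\,dV\leq CKR^{n-2}$. Hence there is a subset $\cT'\subset\cT$ with at least $K/2$ elements such that
\begin{align}\label{upper}
\inf_{B_i}u\leq C\quad\mbox{for } i\in\cT'.
\end{align}
For $i\in\cT$, test (\ref{ueq}) with $\zeta^2/u$, where $\zeta$ is a cutoff function supported in $2B_i$ and equal to one on $B_i$. This gives
\begin{align*}
\rho_i^{-2}\int_{B_i}u^{-1}dV\leq\int(|\nabla\zeta|^2+W\zeta^2)\,dV\leq CR^{n-2}.
\end{align*}
So the mean of $u$ on $B_i$ is at least $c$. Since $\Delta u\leq Wu$, (\ref{harn}) yields
\begin{align}\label{lower}
u\geq c\quad\mbox{on } 10B_i,\mbox{ for } i\in\cT.
\end{align}

It follows that $F/u\leq C\rho^{-2}$. Thus $u$ satisfies (\ref{eqn}) on all of $U$, with $\Theta=\Theta(n,v)$. We now fix $\gamma$, and then $\epsilon$, so that Lemma \ref{trace} applies at every point $x$, with
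\begin{align*}
\lambda(x)=\inf_{N_D(x)}u^\gamma.
\end{align*}
By (c), $\lambda(y)\leq(1+\delta)\lambda(x)$ for $y\in N_{D-1}(x)$. By (\ref{upper}), (\ref{lower}) and (c), we may take $\gamma$ so small that
\begin{align}\label{norm}
u^\gamma\geq\tfrac12\mbox{ on the support of }F,\qquad \tfrac12\leq\lambda\leq2\mbox{ on }\bigcup_{i\in\cT'}B_i.
\end{align}
From now on $\tilde g=u^{2\gamma}g$, and $\tilde d$ is its length distance on $U$.

\begin{lemma}\label{contain}
If $i\in\cF$ and $y\in B_i$, then
\begin{align*}
\tilde d(y,Z)\leq(1+4\delta)\lambda(y)\rho(y)\qquad\mbox{and}\qquad\tilde B(y,\tilde d(y,Z))\subset G.
\end{align*}
\end{lemma}
\begin{proof}
Choose $z\in Z$ with $\rho(y)=r_z+d(y,z)$. Along a minimizing $g$-geodesic from $y$ to $z$, the function $\rho$ decreases at unit speed. Cut this geodesic at the points where $\rho=2^{-l}\rho(y)$. By (a) and (c), its $\tilde g$-length is at most
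\begin{align*}
\sum_{l\geq0}(1+\delta)^l\lambda(y)\,2^{-l}\rho(y)\big(\tfrac12+\delta\big)\leq(1+4\delta)\lambda(y)\rho(y).
\end{align*}

Now consider a curve from $y$ to a point $q$, of $\tilde g$-length less than $\tilde d(y,Z)$. If it stays in $B(y,(1-\tau)\rho(y))$, then $q\in G$. Otherwise let $y'\in S_i$ be its first exit point. The part before $y'$ has $\tilde g$-length at least $(1-\tau)\lambda(y)\rho(y)$. The remainder therefore has $\tilde g$-length less than $2\tau\lambda(y)\rho(y)$.

If $\rho(y')\geq10\tau\rho(y)$, the remainder cannot leave $B(y',\rho(y')/2)$, because this ball lies in $N_D(y)$, where $u^\gamma\geq\lambda(y)$. The ball also lies in $N_D(x_i)$, so $q\in G$.

If $\rho(y')<10\tau\rho(y)$, then $y'\in B_j$ for a child $j$ of $i$. By the triangle inequality, the remainder has $\tilde g$-length less than $\tilde d(y',Z)$, so we can repeat the argument from $y'$. The process stops because $\cF$ is finite and $\rho_j<\rho_i$.
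\end{proof}

\subsection{Sorting the geodesics}
Let $\cO$ consist of $\cM$ together with, for each $z\in Z$, one index $j$ such that $z\in B_j$. By (\ref{marks}), $\#\cO\leq C(1+\Lambda/\epsilon)$. Put
\begin{align*}
O=\bigcup_{j\in\cO}\overline{2B_j},\qquad Y=\bigcup_{i\in\cT'}B_i\setminus\bigcup_{j\in\cO}4B_j.
\end{align*}
A ball $4B_j$ which meets some $B_i$ with $i\in\cT$ has volume at most $CR^n$. Hence
\begin{align}\label{Ylow}
\Vol(Y)\geq(cK-C\,\#\cO)R^n.
\end{align}
For $x\in Y$ let $\ell(x)=\tilde d(x,O)$. By Lemma \ref{contain} and (\ref{norm}),
\begin{align}\label{ball}
\ell(x)\leq CR,\qquad\tilde B(x,\ell(x))\subset G\setminus O.
\end{align}

For $j\in\cO$ put $h_j=\theta\rho_j\lambda(x_j)$. Cover $\overline{3B_j}$ by at most $C$ balls $Q$ of radius $\theta\rho_j/4$. By (a), each $Q$ has $\tilde d$-diameter less than $2h_j$. Define
\begin{align*}
Y_Q=\{x\in Y:\tilde d(x,Q)+h_j\leq\ell(x)\}.
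\end{align*}
These sets cover $Y$. Indeed, a shortest path from $x\in Y$ to $O$ exists by (\ref{ball}), and it ends on some $\overline{2B_j}$. After it last crosses $\partial(3B_j)$, it still has $\tilde g$-length at least $h_j$.

If $x,y\in Y_Q$, then passing through $Q$ gives the strict inequality
\begin{align*}
\tilde d(x,y)<\ell(x)+\ell(y).
\end{align*}
Every curve from $x$ to $y$ which is shorter than $\ell(x)+\ell(y)$ lies in the union of $\tilde B(x,\ell(x))$ and $\tilde B(y,\ell(y))$. So $x$ and $y$ are joined by a minimizing $\tilde g$-geodesic of length at most $CR$, contained in $G\setminus O$. Along it, Lemma \ref{comp}, (\ref{WF}) and (\ref{norm}) give
\begin{align*}
\cR\geq-\gamma Fg\geq-CR^{-2}\tilde g.
\end{align*}

Fix $x\in Y_Q$ and apply (\ref{jac1}) along the geodesics from $x$ to $Y_Q$. By (\ref{norm}) we have $\tilde B(x,R/100)\subset N_1(x)$. Using also (b), we obtain
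\begin{align*}
\Vol(Y_Q)\leq4\tilde V(Y_Q)\leq C\tilde V(\tilde B(x,R/100))\leq CR^n.
\end{align*}
There are at most $C\,\#\cO$ sets $Y_Q$. Comparing with (\ref{Ylow}) gives $K\leq C\,\#\cO$. This proves Proposition \ref{count}, and with it Theorem \ref{main}. \qed

\section{Curvature decay and ALE ends}

In this section we prove Theorem \ref{ale}. Assume that $|Rm|\leq\kappa r^{-2}$ outside a compact set, with $\kappa>0$ small. We work only where $r$ is large. The balls $N_D(x)$ and the distance $d_\rho$ now refer to $\rho=r$. Constants $C,c$ depend only on $n$ and $v$, while $C_0$ may depend on $g$.

By \cite{CGT}, the injectivity radius at $x$ is at least $c\,r(x)$. So $N_D(x)$ has volume at most $C(D)r(x)^n$, and contains at most $C(D)$ points which are $1$-separated for $d_\rho$. The Riccati inequality gives $\Delta r\leq(n-1+C\kappa)/r$ for large $r$, in the sense of distributions. In particular,
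\begin{align}\label{rough}
\Vol(B(p,t))\leq C_0t^{n+C\kappa}\quad\mbox{for large } t.
\end{align}
Define a signed measure $\nu=r^{1-n}\big((n-1)/r-\Delta r\big)$. It satisfies
\begin{align}\label{nu}
\int\psi\,d\nu=\int r^{1-n}\langle\nabla\psi,\nabla r\rangle\,dV,\qquad \nu\geq|\nu|-C\kappa r^{-n}dV,
\end{align}
for compactly supported Lipschitz $\psi$. Put $\beta(x)=|\nu|(N_{20}(x))$. This scale invariant quantity measures the failure of $M$ to be a cone near $x$.

\begin{lemma}\label{cone}
For each $\alpha>0$ there is $a(\alpha)>0$ with the following property. If $\kappa\leq a(\alpha)$ and $\beta(x)\leq a(\alpha)$, then there are a group $\Gamma\subset O(n)$ of order at most $C$, acting freely on $S^{n-1}$, and an embedding
\begin{align*}
\Phi:\{1/20<|y|<20\}/\Gamma\rightarrow M
\end{align*}
with $x\in\Phi(\{|y|=1\})$, such that $r(x)^{-2}\Phi^*g$ is $\alpha$-close to the flat metric in $C^1$, and $r\circ\Phi/r(x)$ is uniformly $\alpha$-close to $|y|$.
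\end{lemma}
\begin{proof}
Consider a sequence of manifolds and points with $\kappa\rightarrow0$ and $\beta(x)\rightarrow0$, rescaled so that $r(x)=1$. By Cheeger--Gromov compactness \cite[Chapter 11]{Pe}, a subsequence of the sets $N_{20}(x)$ converges locally in $C^{1,1/2}$ to a flat manifold. The functions $r$ converge locally uniformly to a $1$-Lipschitz weak solution of $\Delta\varrho=(n-1)/\varrho$, which is therefore smooth. Limits of geodesics to $p$ show that $|\nabla\varrho|=1$.

Bochner's formula gives $|\nabla^2\varrho|^2=(n-1)/\varrho^2$. This is the equality case of the Cauchy--Schwarz inequality, so $\nabla^2\varrho=(g-d\varrho\otimes d\varrho)/\varrho$. Thus the level set $\{\varrho=1\}$ has constant curvature one. Its geodesics from the base point extend beyond length $\pi$, and its dimension is at least two. By Myers' argument, the component through the base point is compact, so it is a space form $S^{n-1}/\Gamma$. The gradient flow of $\varrho$ embeds the required cone annulus isometrically in the limit. The injectivity radius bound controls the order of $\Gamma$. The lemma follows.
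\end{proof}

Fix a small $\alpha_0=\alpha_0(n,v)$. Let $a\leq a(\alpha_0)$, and assume $\kappa\leq a$. Put $A_k=\{2^k\leq r<2^{k+1}\}$. If $x\in A_k$ and $\beta(x)\leq a$, we call
\begin{align*}
E=A_k\cap\operatorname{im}\Phi
\end{align*}
a {\em neck} of level $k$, and we put $E^+=A_{k+1}\cap\operatorname{im}\Phi$.

The image of $\Phi$ meets $\{2^{k-2}<r<2^{k+3}\}$ in a relatively open and closed set. Hence $E$ and $E^+$ are the intersections of $A_k$ and $A_{k+1}$ with the component of this annulus containing $x$. It follows that, for distinct necks of level $k$, the sets $E\cup E^+$ are disjoint, and they are open and closed in $A_k\cup A_{k+1}$. It also follows that $E^+$ is a neck if it contains a point where $\beta\leq a$. A {\em chain} is a sequence of necks $E_i,E_{i+1},\dots$, indexed by level, with $E_{k+1}=E_k^+$.

Let $\chi$ be a smooth nondecreasing function equal to $0$ on $(-\infty,1]$ and to $1$ on $[2,\infty)$. Put $\psi_k=\chi(2^{-k}r)-\chi(2^{-k-1}r)\geq0$. For $E\subset A_k$, put
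\begin{align*}
m(E)=\int_Er^{1-n}\,2^{-k}\chi'(2^{-k}r)\,dV.
\end{align*}
By (\ref{nu}), for every neck $E$ of level $k$,
\begin{align}\label{flux}
\begin{split}
\int\psi_k\,d\nu&=m(A_k)-m(A_{k+1}),\\
\int_{E\cup E^+}\psi_k\,d\nu&=m(E)-m(E^+).
\end{split}
\end{align}
If Lemma \ref{cone} applies with a given $\alpha$ at a point of $E$, then $m(E)$ and $m(E^+)$ are within $C\alpha$ of $n\omega_n/\#\Gamma$. These values form a finite set. So, for $\alpha_0$ small, $\#\Gamma$ is constant along any chain. This is what keeps the errors in (\ref{nu}) from accumulating.

\begin{lemma}\label{chain}
Given $b>0$, if $\kappa$ is sufficiently small, then every chain $E_i,\dots,E_j$ satisfies $m(E_j)\leq m(E_i)+b$.
\end{lemma}
\begin{proof}
By (\ref{nu}) and (\ref{flux}), $m(E_{k+1})\leq m(E_k)+C\kappa$. Let $l$ be a large integer depending on $b$, and take $\kappa$ so small that $Cl\kappa\leq\min\{b/4,1\}$. If $j-i\leq2l$, we are done.

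Otherwise consider the first $l$ necks. By (\ref{nu}) and (\ref{flux}), the $|\nu|$-measure of their union, omitting the first and last, is at most $m(E_i)+Cl\kappa\leq C$. If $x\in E_k$ and $k$ is at least $50$ levels from both ends of this range, then $N_{20}(x)$ lies in that union. So one such point has $\beta(x)\leq C/l$. For $l$ large and $\kappa$ small, Lemma \ref{cone} shows that $m(E_k)$ is within $b/4$ of $n\omega_n/\#\Gamma$. In the same way we find $E_{k'}$ with this property among the last $l$ necks. Then
\begin{align*}
m(E_j)\leq m(E_{k'})+b/4\leq m(E_k)+3b/4\leq m(E_i)+b,
\end{align*}
as claimed.
\end{proof}

\begin{proposition}\label{bad}
If $\kappa$ is sufficiently small in terms of $n$, $v$ and $a$, then the set $\cB=\{\beta>a\}$ is bounded.
\end{proposition}
\begin{proof}
Fix a large $k_0$, and let $k_1>k_0$. Put $w_k=\min\{1,2^{k_1-k}\}$ and
\begin{align*}
\psi=\sum_{k\geq k_0}w_k\psi_k.
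\end{align*}
By (\ref{rough}), all sums below converge when $C\kappa<1$. Since $w_k$ is nonincreasing, summation by parts in (\ref{flux}) gives
\begin{align}\label{total}
\int\psi\,d\nu\leq m(A_{k_0}).
\end{align}
Let $\{y_l\}$ be a maximal subset of $\cB\cap\{r\geq2^{k_0+40}\}$ which is $1$-separated for $d_\rho$. Let $S=\sum_lw_{k(l)}$, where $y_l\in A_{k(l)}$. In what follows, $C_0$ may depend on $k_0$ but not on $k_1$.

Call a neck {\em free} if it contains a point at $d_\rho$-distance more than $50$ from $\cB$. Every such point lies in a free neck. The set $E\cup E^+$ has $d_\rho$-diameter less than $10$. So if $E$ is free, then $E^+$ is a neck, and $E\cup E^+$ misses $N_{20}(y)$ for every $y\in\cB$. Write $\psi=\psi'+\psi''$, where
\begin{align*}
\psi'=\sum_{k\geq k_0}\ \sum_{E\ \mathrm{free,\ of\ level}\ k}w_k\psi_k\,1_{E\cup E^+}.
\end{align*}
Then $\psi''\geq0$, and $\psi''=\psi\geq cw_{k(l)}$ on $N_{20}(y_l)$.

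We use the following observation. Given $x\in A_{k+1}$, let $x^-\in A_k$ be the midpoint of a minimizing geodesic from $p$ to $x$. Then $d_\rho(x,x^-)<1$, and if $x^-$ lies in a neck $E$, then $x\in E^+$. Therefore, unless $x\in E^+$ for a free neck $E$, the point $x$ is within $d_\rho$-distance $51$ of $\cB$.

It follows that $\psi''$ vanishes outside the $51$-neighborhood of $\cB$. By (\ref{nu}) and bounded overlap,
\begin{align*}
\int\psi''d\nu\geq caS-C\kappa S-C_0.
\end{align*}

Group the free necks of level at least $k_0$ into maximal chains. By (\ref{flux}), Lemma \ref{chain} and summation by parts, a chain starting at level $i$ contributes at least $-bw_i$ to $\int\psi'd\nu$. By the observation, each chain starts either at level $k_0$ or within distance $51$ of $\cB$. At most $C$ necks meet any ball $N_{60}(y_l)$. Hence
\begin{align*}
\int\psi'd\nu\geq-CbS-C_0.
\end{align*}

Choose $b$, and then $\kappa$, so that $Cb+C\kappa\leq ca/2$. By (\ref{total}), $S$ is bounded independently of $k_1$. Letting $k_1\rightarrow\infty$, we see that there are only finitely many points $y_l$.
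\end{proof}

\begin{proof}[Proof of Theorem \ref{ale}]
Take $a=a(\alpha_0)$, and take $\kappa_0$ from Proposition \ref{bad}. For large $k$, the set $A_k$ is a finite disjoint union of necks. The map $E\mapsto E^+$ between the necks of consecutive levels is injective, and it is surjective by the observation above. So the number of necks is eventually constant. This gives $\Vol(A_k)\leq C_02^{kn}$, and hence (\ref{evg}). The ends of $M$ are the finitely many infinite chains.

Along a chain, choose charts from Lemma \ref{cone} centered at points with $r=2^k$, and rescale their domains by $2^k$. The transition map between consecutive charts almost preserves $|y|$ and is almost an isometry of flat metrics. Its second derivatives are controlled by the Christoffel symbols. So, in the scale invariant $C^2$ norm, it is close to an isometry of cone annuli preserving $|y|$, with an error tending to zero with $\alpha$. We compose the charts successively with these isometries and interpolate on the overlaps, as in \cite{BKN}. For $\alpha_0$ small, this gives a diffeomorphism from the complement of a ball in $\mathbb{R}^n/\Gamma$ onto the end.

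If (\ref{decay}) holds, Proposition \ref{bad} applies for every small $a>0$. Thus $\beta(x)\rightarrow0$ as $x\rightarrow\infty$, and the charts can be chosen with $\alpha\rightarrow0$ along each chain. The resulting coordinates are ALE of order $0$.
\end{proof}

\section{Critical metrics and sharpness}\label{last}

\begin{proof}[Proof of Corollary \ref{global}]
The volume estimate is Theorem \ref{main} with $\eta=1$. If $M$ has at least $N$ ends, then for large $r$ the ball $B(p,2r)$ contains $N$ disjoint balls of radius $r/2$. By (\ref{nc}), $N\leq C(1+\Lambda)$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{compact}]
The lower volume bound extends to $s\leq2\operatorname{diam}(M_i)$ with $v/4^4$ in place of $v$. Theorem \ref{main} then gives the upper bound for $s\leq\operatorname{diam}(M_i)$, and hence for all $s$. Since the volume is one, the diameters are bounded above and below.

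We now quote the part of \cite[Section 4]{TV3} from (4.1) through Proposition 4.1, in the numbering of the arXiv version. It states that a sequence in the given classes, with an $L^2$ curvature bound and with lower and upper bounds on the volume ratios, subconverges to a multi-fold with finitely many singular points, each of which is a smooth orbifold point on every cone. The bounds on the Betti number or the Sobolev constant serve in \cite{TV3} to establish the upper volume bound, which we have just proved. The limit is compact and connected by the diameter bound.
\end{proof}

We next show that Theorem \ref{main} is optimal in the sense stated in the introduction. Fix a metric on $\mathbb{R}^n\#\mathbb{R}^n$ which is Euclidean outside a compact set. Using copies of its neck scaled by a small factor $t$, attach $k$ copies of $\mathbb{R}^n$ to a fixed $\mathbb{R}^n$, at distinct points of $B(p,1/2)\setminus\{p\}$. For $t$ small, the resulting manifold satisfies (\ref{nc}) with $v=v(n)$, and
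\begin{align*}
\Vol(B(p,1))\geq c(n)k,\qquad\int Ric_-^q\,dV=C(n,q)\,k\,t^{n-2q}.
\end{align*}
Taking $q=n/2$ shows that the linear dependence in (\ref{mainest}) cannot be improved. Letting $t\rightarrow0$ shows that no bound on the $L^q$ norm with $q<n/2$ controls the volume.

If instead we attach a single flat torus of size $s$ by a neck of size $t\ll s$, then $v$ and $\int Ric_-^{n/2}dV$ stay controlled. A function equal to one on the torus and cut off across the neck has Dirichlet energy of order $t^{n-2}$, while the square of its $L^{2^*}$ norm is of order $s^{n-2}$. So the hypotheses of Theorem \ref{main} do not bound the Sobolev constant.

\begin{remark}
Two questions remain. We do not know whether (\ref{evg}) follows from (\ref{nc}) and the one-sided condition $Ric\geq-o(r^{-2})$ alone. Section 3 uses the summability of $\cE(B_j)$, and Lemma \ref{chain} uses the discreteness of the volumes of spherical space forms. We also have not determined the optimal rate at which the volume ratio in Theorem \ref{main} approaches $\omega_n$ from above as the curvature integral tends to zero.
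\end{remark}

\end{document}
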